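\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CO}{{\mathcal O}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\GG}{{\mathbf G}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title{Sharp Bounds for Canonically Fibered Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
M. Chen and C. Hacon proved that the fibers of the canonical map of a Gorenstein minimal threefold of general type are bounded: a curve fiber has genus at most $487$ and a surface fiber has geometric genus at most $434$. We show that the optimal constants are $325$ and $88$. We also show that the largest genus of a canonical pencil on a surface of general type is $28$.
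\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the Results}

Let $X$ be a projective variety with canonical singularities and $p_g(X)\ge 2$. We say that $X$ is \emph{canonically fibered} if the map $\varphi$ given by $|K_X|$ is not generically finite. Resolving $X$ and $\varphi$ and taking the Stein factorization, we obtain a fibration $h:X'\to T$. A general fiber $F$ of $h$ is smooth and irreducible, and we call it the \emph{canonical fiber} of $X$.

A. Beauville \cite{B1} proved that the genus of $F$ is bounded when $X$ is a surface of general type. We are concerned with Gorenstein minimal threefolds of general type, that is, with varieties $X$ such that
\begin{enumerate}
\item[G1.] $X$ is a projective threefold with $\BQ$-factorial terminal singularities and
\item[G2.] $K_X$ is Cartier, nef and big.
\end{enumerate}
For such $X$, M. Chen \cite{C} bounded $F$ when $p_g(X)$ is large. Chen and Hacon \cite{CH} then proved, with no assumption on $p_g(X)$, that $g(F)\le 487$ if $F$ is a curve and $p_g(F)\le 434$ if $F$ is a surface. There is no bound if $K_X$ is not required to be Cartier \cite{CJ}. Chen and Cui \cite{CC} lowered the two constants to $91$ and $37$ for large $p_g(X)$. They also found threefolds with $g(F)=13$ and with $p_g(F)=19$, as well as surfaces with $g(F)=13$. These seem to be the largest values on record, which leaves the following problem.

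\begin{prob}
Find the optimal constants in the theorem of Chen and Hacon.
\end{prob}

Our main result solves it.

\begin{thm}\label{THMMAIN}
Let $X$ be a canonically fibered threefold satisfying G1 and G2, with canonical fiber $F$.
\begin{enumerate}
\item If $F$ is a curve, then $g(F)\le 325$.
\item If $F$ is a surface, then $p_g(F)\le 88$.
\end{enumerate}
Both bounds are attained by smooth threefolds with ample canonical class. If equality holds, then $X$ is a holomorphic fiber bundle over a curve of genus $2$, whose fiber $S$ is a ball quotient with $K_S^2=36$ in case (1) and $K_S^2=27$ in case (2).
\end{thm}

Along the way we find the optimal constant in Beauville's theorem.

\begin{thm}\label{THMSURF}
The canonical fiber of a canonically fibered surface of general type has genus at most $28$, and this value occurs.
\end{thm}

The examples rest on published facts about two fake projective planes, some of which were obtained by computer. These are stated in \S\ref{SECKNOWN}, together with the known results on threefolds that we use. The argument is summarized in \S\ref{SECPLAN}. In \S\ref{SECBOUNDS} we deduce the upper bounds from an inequality for threefolds fibered over curves, which is proved in \S\ref{SECSLOPE}. In \S\ref{SECFPP} we study curves on the two fake projective planes, and in \S\ref{SECEX} we construct the extremal varieties.

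\subsection*{Convention}
The ground field is $\BC$. For a threefold $X$ we write $p_g=p_g(X)$, $q=h^1(\CO_X)$ and
\begin{equation}\label{ECHI}
\chi=\chi(\omega_X)=p_g-h^2(\CO_X)+q-1.
\end{equation}

\section{Known Results}\label{SECKNOWN}

\subsection{Gorenstein Minimal Threefolds}

Let $X$ satisfy G1 and G2. Its singularities are isolated. Riemann--Roch and Kawamata--Viehweg vanishing give
\begin{equation}\label{ERR}
c_2(X)K_X=24\chi\quad\text{and}\quad h^0(2K_X)=\tfrac12K_X^3+3\chi .
\end{equation}
Here $c_2(X)K_X$ stands for $c_2(X')\pi^*K_X$, where $\pi:X'\to X$ is a resolution. The Miyaoka--Yau inequality $3K_X^3\le 8c_2(X)K_X$ of \cite{GKPT} therefore reads as follows.

\begin{thm}[Greb--Kebekus--Peternell--Taji]\label{THMMY}
If $X$ satisfies G1 and G2, then $0<K_X^3\le 64\chi$.
\end{thm}

The next statement is essentially \cite[Proposition 2.1]{CH}. We include the proof because we also need the bound on $q$.

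\begin{prop}[Chen--Hacon]\label{PROPCASES}
If $X$ satisfies G1 and G2 and $p_g\ge2$, then one of the following holds.
\begin{enumerate}
\item[(A)] $\chi\le p_g$ and $q\le 3p_g$.
\item[(B)] The Albanese map is a fibration $f:X\to B$ over a curve of genus $q\ge2$, whose general fiber $S$ is a smooth minimal surface of general type with $q(S)=0$. The numbers $r=p_g(S)\ge1$ and $e=\deg f_*\omega_{X/B}\ge0$ satisfy
\begin{equation}\label{EB}
\chi=e+(r+1)(q-1)\quad\text{and}\quad p_g\ge e+r(q-1).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
If $q\le 1$, then (A) holds by \eqref{ECHI}. Let $q\ge2$. We compute cohomology on a smooth model $X'$. If $f:X'\to B$ is a fibration over a curve of genus $b$ with general fiber $S$, then the sheaves $R^if_*\omega_{X'/B}$ are nef vector bundles \cite{F,Ko}. Hence
\begin{equation}\label{ENEF}
\chi(R^if_*\omega_{X'})\ge h^i(\omega_S)(b-1).
\end{equation}
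Since $p_g>0$ forces $p_g(S)>0$, this gives $b\le p_g+1$.

Suppose that the Albanese image is a curve. Then $b=q$ and
\[
\chi=\chi(f_*\omega_{X'})-\chi(R^1f_*\omega_{X'})+q-1 .
\]
By \eqref{ENEF} we get (A) if $q(S)>0$. If $q(S)=0$, then $R^1f_*\omega_{X'}=0$ and we get (B).

Suppose that the Albanese image has dimension at least $2$. For general $\xi\in\Pic^0(X')$, generic vanishing \cite{GL} and semicontinuity give
\begin{equation}\label{EGV}
\chi=h^0(\omega_{X'}\otimes\xi)-h^1(\omega_{X'}\otimes\xi)\le p_g-h^2(\xi^{-1}).
\end{equation}
It remains to bound $q$. If there are $1$-forms with $\alpha_1\wedge\alpha_2\wedge\alpha_3\ne0$, then $\alpha\mapsto(\alpha\wedge\alpha_i\wedge\alpha_j)_{i<j}$ is injective, so $q\le3p_g$.

Otherwise the Stein factorization of the Albanese map is a surface. Let $Z$ be a smooth model of it, so that $q(Z)=q$. Pullback is injective on the cohomology of unitary flat line bundles, so $h^2(\xi^{-1})\ge h^2(Z,\xi^{-1})=\chi(\CO_Z)$. Thus $\chi(\CO_Z)<p_g$ by \eqref{EGV}. If $Z$ is of general type, then $\chi(\CO_Z)\ge q-3$ by \cite{B2}. If not, then either $q=2$ or $Z$ has an elliptic fibration over a curve of genus $b\ge q-1$. In every case $q\le p_g+2\le 3p_g$.
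\end{proof}

\subsection{Two Fake Projective Planes}

A fake projective plane $P$ is a smooth quotient $\Pi\backslash\BB$ of the complex $2$-ball with $p_g(P)=q(P)=0$. It has $K_P^2=9$ and $b_2(P)=1$. We use the surfaces
\[
P_7=(a=7,p=2,\emptyset,D_32_7),\qquad P_{15}=(a=15,p=2,\{3,5\},(D3)_3)
\]
in the notation of Cartwright and Steger. Equations for $P_7$ were found by Borisov and Keum \cite{BK}.

\begin{thm}[Prasad--Yeung, Cartwright--Steger, Keum, Catanese--Keum]\label{THMFPP}
Let $a\in\{7,15\}$, $P=P_a=\Pi\backslash\BB$ and $\ell=\BQ(\sqrt{-a})$.
\begin{enumerate}
\item There is a division algebra $\CD$ of degree $3$ over $\ell$, with an involution of the second kind, whose projective unitary group $\GG$ is a $\BQ$-form of $\mathrm{PU}(2,1)$. The group $\Pi$ is normal in a maximal arithmetic subgroup $\Gamma\subset\GG(\BQ)$, and $\Aut(P)=\Gamma/\Pi$.
\item $\Aut(P_7)$ is nonabelian of order $21$ and $H_1(P_7,\BZ)=(\BZ/2)^4$. Both $\Aut(P_{15})$ and $H_1(P_{15},\BZ)$ have order $3$.
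\item Every nontrivial automorphism of $P$ has exactly three fixed points. The singularities of $Y=P/\Aut(P)$ are three points of type $A_2$ and, if $a=7$, one point of type $\frac17(1,5)$.
\item Exactly one nonzero torsion class in $\Pic(P_7)$ is fixed by the automorphisms of order $7$.
\item $P_{15}$ contains no curve of self-intersection $1$.
\end{enumerate}
\end{thm}

See \cite{PY,CS} for (1) and (2), \cite{K} for (3), and \cite{CK} for (4) and (5).

Fix $\sigma\in\Aut(P_7)$ of order $3$. By (4), the torsion of $\Pic(P_7)$ is the sum of a trivial representation and a faithful $3$-dimensional representation of $\Aut(P_7)$ over $\BZ/2$. So $\sigma$ fixes exactly three nonzero torsion classes $\tau_1,\tau_2,\tau_3$. Their sum is zero, and one of them is the class in (4). They define an \'etale $(\BZ/2)^2$-cover $S_4\to P_7$. Such covers were first considered by Yeung \cite{Y}, and the following is proved in \cite{R}.

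\begin{thm}[Rito]\label{THMRITO}
The canonical system of $S_4$ has no base points.
\end{thm}

\section{Plan of the Proof}\label{SECPLAN}

The invariants of $F$ are controlled by $K_X^3$, and they can be large only if $p_g$ is small. As in the work of Du and Hu \cite{DH} on the canonical degree, we combine Theorem \ref{THMMY} with Proposition \ref{PROPCASES}. In each part of Theorem \ref{THMMAIN} this leaves a single case:
\begin{itemize}
\item $X$ is fibered over a curve $B$ of genus $2$, and
\item $f_*\omega_{X/B}$ has degree $0$ and rank $p_g$, where $p_g=3$ in part (1) and $p_g=2$ in part (2).
\end{itemize}
Here Theorem \ref{THMMY} is too weak. We show instead that $K_{X/B}^3=0$, so that $K_X^3=6K_S^2$, and apply the Miyaoka--Yau inequality to $S$.

Conversely, this tells us to look for examples among the free quotients of $S\times C$, where $C$ is a curve and $S$ is an abelian cover of a fake projective plane of degree $4$ or $3$. The invariants of $F$ reach the bounds provided that the singularities of the fibers along the base locus of $|K_X|$ do not lower them. For this we need certain pairs of curves on the fake projective plane to have no common singular point. By symmetry, such a point would be fixed by an automorphism of order $3$. We prove that the three fixed points are Galois conjugate. So one common singular point would give three, which is too many for the intersection number.

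\section{Numerical Bounds for the Canonical Fiber}\label{SECBOUNDS}

\subsection{Surfaces}\label{SSSURF}

Let $S$ be a canonically fibered minimal surface of general type, and let $C\subset S$ be the image of $F$. Then $C$ is nef and $K_S-dC$ is numerically equivalent to an effective divisor for some $d\ge p_g(S)-1$. Hence
\[
2g(F)-2\le K_SC+C^2\le 2K_SC\le\frac{2K_S^2}{d}\le\frac{18(p_g(S)+1)}{p_g(S)-1}\le54 .
\]
This is the upper bound in Theorem \ref{THMSURF}.

\subsection{The Relative Inequality}

The following will be proved in \S\ref{SECSLOPE}.

\begin{prop}\label{PROPSLOPE}
Let $X$ satisfy G1 and G2, and let $f:X\to B$ be a fibration over a smooth curve of genus $b$ with general fiber $S$. Then
\begin{equation}\label{ESLOPE}
\boxed{0\le K_{X/B}^3\le 96\big(\chi(\omega_X)-(b-1)\chi(\CO_S)\big).}
\end{equation}
\end{prop}

In case (B) of Proposition \ref{PROPCASES} the right hand side equals $96e$. Since $K_X^3=K_{X/B}^3+6(b-1)K_S^2$ and $K_S^2\le9\chi(\CO_S)$, we obtain in that case
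\begin{equation}\label{EFLAT}
q=2,\ e=0\quad\Longrightarrow\quad K_{X/B}^3=0,\quad K_X^3=6K_S^2\le54(r+1).
\end{equation}

For the rest of this section $X$ is as in Theorem \ref{THMMAIN}. We take a resolution $\pi:X'\to X$ on which the moving part $|M|$ of $|\pi^*K_X|$ has no base points.

\subsection{Fibrations by Curves}\label{SSCURVES}

Suppose that $F$ is a curve and let $C=\pi(F)$. Then $F$ is the normalization of $C$. The canonical image has degree at least $p_g-2$, so $M^2\equiv dF$ with $d\ge p_g-2$. As $\pi^*K_X$ and $M$ are nef and their difference is effective,
\begin{equation}\label{EDEG}
K_X^3\ge\pi^*K_X\cdot M^2\ge(p_g-2)K_XC .
\end{equation}

\begin{lem}\label{LEMGENUS}
We have $2g(F)-2\le3K_XC$.
\end{lem}

\begin{proof}
Choose two hyperplanes meeting the canonical image transversally at the general point $\varphi(C)$. They give $s_1,s_2\in H^0(K_X)$ which cut out $C$ transversally at a general point of $C$. Let $\theta$ be a local generator of $\omega_X$ and write $s_i=u_i\theta$. The formula
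\[
\partial(v)=\frac{dv\wedge du_1\wedge du_2}{\theta}
\]
defines a derivation on the smooth locus of $X$, and hence a derivation of $\CO_X$ by normality. It kills $u_1$ and $u_2$, which generate the ideal of $C$ at a general point of $C$. So it preserves the ideal of $C$ and induces a nonzero derivation of $\CO_C$.

Replacing $\theta$ by $\varepsilon\theta$ multiplies this derivation by $\varepsilon^{-3}$. We thus have a global nonzero derivation $\CO_C\to\CO_C(3K_X)$. In characteristic zero, derivations extend to the normalization \cite{S}. This gives a nonzero map $\omega_F\to\CO_F(3\pi^*K_X)$.
\end{proof}

By the lemma, it suffices to show that $K_XC\le216$. In case (A), Theorem \ref{THMMY} and \eqref{EDEG} give $K_XC\le64p_g/(p_g-2)\le192$.

Consider case (B). If $r\le2$, then $\varphi$ maps $S$ into a line. Since the canonical image is a surface, $r=2$ and $F$ is the canonical fiber of $S$. So $g(F)\le28$ by \S\ref{SSSURF}.

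Let $r\ge3$. Then \eqref{EB} gives $\chi\le p_g+q-1\le\frac43p_g$. If $p_g\ge4$, it follows that
\[
K_XC\le\frac{256\,p_g}{3(p_g-2)}<171 .
\]
If $p_g=3$, then \eqref{EB} forces $r=3$, $q=2$ and $e=0$. By \eqref{EDEG} and \eqref{EFLAT}, $K_XC\le K_X^3=6K_S^2\le216$.

Therefore $g(F)\le325$, with equality only in the last case and only if $K_S^2=36$.

\subsection{Fibrations by Surfaces}\label{SSPENCILS}

Suppose that $F$ is a surface. Then $T$ is a curve and $M=h^*A$ with $\deg A\ge p_g-1$. By Riemann--Roch on $T$,
\[
h^0(2K_X)\ge h^0(K_{X'}+M)\ge\chi(h_*\omega_{X'})+(p_g-1)\,p_g(F).
\]
The Leray spectral sequence gives $h^1(h_*\omega_{X'})\le h^1(\omega_{X'})=h^2(\CO_X)$. So $\chi(h_*\omega_{X'})\ge\chi-q+1$ by \eqref{ECHI}. Using \eqref{ERR} and Theorem \ref{THMMY}, we find
\begin{equation}\label{EPG}
(p_g-1)\,p_g(F)\le\tfrac12K_X^3+2\chi+q-1\le34\chi+q-1 .
\end{equation}

In case (A) this gives $p_g(F)\le(37p_g-1)/(p_g-1)\le73$.

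Consider case (B). If $r=1$, then $\varphi$ factors through $f$ and $p_g(F)=1$. Let $r\ge2$. Then $q-1\le\frac12p_g$ and $\chi\le\frac32p_g$ by \eqref{EB}. If $p_g\ge3$, it follows that
\[
p_g(F)\le\frac{103\,p_g}{2(p_g-1)}<78 .
\]
If $p_g=2$, then \eqref{EB} forces $r=2$, $q=2$, $e=0$ and $\chi=3$. By \eqref{EFLAT}, $K_X^3=6K_S^2\le162$. The first inequality in \eqref{EPG} now gives $p_g(F)\le81+6+1$.

Therefore $p_g(F)\le88$, with equality only in the last case and only if $K_S^2=27$.

\section{Threefolds Fibered over Curves}\label{SECSLOPE}

\subsection{Proof of Proposition \ref{PROPSLOPE}}

The bundles $f_*\omega_{X/B}^{\otimes m}$ are nef \cite{V}. Since $K_X$ is semiample, $\omega_{X/B}^{\otimes m}$ is a quotient of $f^*f_*\omega_{X/B}^{\otimes m}$ for some $m>0$. So $K_{X/B}$ is nef, which gives the first inequality.

For the second we apply Bogomolov's inequality to the relative cotangent sheaf. Nonreduced fibers contribute a correction term, which we compute as for fibered surfaces in \cite[\S5]{X}.

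Let $\pi:X'\to X$ be a resolution which is an isomorphism over the smooth locus. Put $f'=f\circ\pi$ and $H=\pi^*K_{X/B}$. Then $K_{X'/B}=H+E$, where $E$ is contracted to points by $\pi$. Hence all intersection numbers involving both $H$ and $E$ vanish. Let
\[
\Delta=\sum_{p\in B}\big(X'_p-(X'_p)_{\mathrm{red}}\big).
\]
This is the divisorial part of the zero scheme of $df'$. So there is an exact sequence
\[
0\longrightarrow\CO_{X'}(f'^*K_B+\Delta)\longrightarrow\Omega_{X'}\longrightarrow Q\longrightarrow0
\]
with $Q$ torsion-free of rank $2$. We have $c_1(Q)=H+E-\Delta$ and
\begin{equation}\label{EC1}
c_1(Q)^2H=H^3-2\Delta H^2+\Delta^2H .
\end{equation}
By \eqref{ERR}, $c_2(X')H=24\chi-(2b-2)c_2(S)$. Noether's formula for $S$ then gives
\begin{equation}\label{EC2}
\begin{aligned}
c_2(Q)H&=c_2(X')H-(f'^*K_B+\Delta)(H-\Delta)H\\
&=24\chi-(2b-2)\big(c_2(S)+K_S^2\big)-\Delta H^2+\Delta^2H\\
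&=24\big(\chi-(b-1)\chi(\CO_S)\big)-\Delta H^2+\Delta^2H .
\end{aligned}
\end{equation}

On a general fiber, $Q|_S=\Omega_S$ and $H|_S=K_S$. The cotangent bundle of a minimal surface of general type is semistable with respect to its canonical class \cite{E}. Hence $Q$ is slope semistable with respect to the curve class $S\cdot H$. This class is a numerically nontrivial product of two nef divisors. Bogomolov's inequality for such polarizations, \cite[Corollary 4.7]{M} or \cite[Theorem 3.2]{L}, says that
\[
\big(4c_2(Q)-c_1(Q)^2\big)H\ge0 .
\]
By \eqref{EC1} and \eqref{EC2}, this means
\[
96\big(\chi-(b-1)\chi(\CO_S)\big)\ge H^3+2\Delta H^2-3\Delta^2H .
\]
We have $\Delta H^2\ge0$ because $H$ is nef. For a very ample divisor $H'$ we have $\Delta^2H'\le0$, by Zariski's lemma on a general member of $|H'|$. Passing to the limit gives $\Delta^2H\le0$. This proves \eqref{ESLOPE}.

\subsection{The Case of Equality}

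Suppose that equality holds in either part of Theorem \ref{THMMAIN}. By \S\ref{SSCURVES} and \S\ref{SSPENCILS}, there is a fibration $f:X\to B$ with $g(B)=2$, $K_{X/B}^3=0$ and $K_S^2=9\chi(\CO_S)$. We show that $f$ is a fiber bundle.

First, $\deg f_*\omega_{X/B}^{\otimes5}=0$. Otherwise this nef bundle has a nonzero ample subbundle. A high symmetric power of that subbundle gives an effective divisor in $|5jK_{X/B}-S|$ for some $j$. Intersecting with $K_{X/B}^2$ yields $0\ge K_S^2$, a contradiction.

The general fibers of $f$ are ball quotients. So they have ample canonical class and are rigid \cite{CV}. Thus $f$ is a fiber bundle over a Zariski open subset of $B$, with finite monodromy group $G\subset\Aut(S)$. Let $\nu:B'\to B$ be the corresponding Galois cover, so that $X$ is birational to $(S\times B')/G$. By \cite[Lemma 3.2]{V} there is a natural, hence $G$-equivariant, inclusion
\[
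H^0(5K_S)\otimes\CO_{B'}\subset\nu^*f_*\omega_{X/B}^{\otimes5}.
\]
Both bundles have the same rank and degree $0$, so they are equal.

The stabilizer of a point of $B'$ acts trivially on the fiber of the second bundle at that point. It therefore acts trivially on $H^0(5K_S)$, and so on $S$. Hence $\nu$ is \'etale and $(S\times B')/G$ is smooth with ample canonical class. It is the canonical model of $X$. A crepant birational morphism onto a smooth variety is an isomorphism, so $X\cong(S\times B')/G$.

\section{Paracanonical Curves on Fake Projective Planes}\label{SECFPP}

\subsection{Two Abelian Covers}

Let $\tau\ne0$ be a torsion class on a fake projective plane $P$. A nonzero $\alpha\in H^0(\Omega_P\otimes\tau)$ would give a closed semipositive form $i\alpha\wedge\bar\alpha$, whose class is nonzero and has square zero. This is impossible because $b_2(P)=1$. By Hodge theory and Serre duality, $H^1(K_P+\tau)=0$. By Riemann--Roch, $|K_P+\tau|$ consists of a single curve $D_\tau$.

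Let $S_3\to P_{15}$ be the \'etale triple cover given by the two nonzero torsion classes $\pm\tau$, and let $S_4\to P_7$ be as in Theorem \ref{THMRITO}. For $n=3,4$, the class $K_{S_n}$ is ample and
\begin{equation}\label{ESN}
K_{S_n}^2=9n,\qquad q(S_n)=0,\qquad p_g(S_n)=n-1 .
\end{equation}
The space $H^0(K_{S_n})$ has a basis $s_1,\dots,s_{n-1}$ with one eigenvector for each nontrivial character of the deck group. The divisors of the $s_i$ are the preimages of the corresponding curves $D_\tau$.

\begin{thm}\label{THMSING}
Let $n\in\{3,4\}$ and $i\ne j$. Then $s_i$ and $s_j$ have finitely many common zeros on $S_n$, and at each of them $ds_i\ne0$ or $ds_j\ne0$.
\end{thm}

The proof depends on the following lemma. We keep the notation of Theorem \ref{THMFPP}. Let $\ell^{\mathrm{ab}}\subset\BC$ be the maximal abelian extension of $\ell$, and put $\CG=\Aut(\BC/\ell^{\mathrm{ab}})$.

\subsection{A Lemma on Fixed Points of Order Three}

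\begin{lem}\label{LEMGALOIS}
The surface $Y=\Gamma\backslash\BB$ has a model over $\ell^{\mathrm{ab}}$ for which $\CG$ permutes the three points of type $A_2$ transitively.
\end{lem}

\begin{proof}
The group $\Gamma$ lies in a compact open subgroup $U$ of the group of finite adelic points of $\GG$. By maximality, $\Gamma=\GG(\BQ)\cap U$. So $Y$ is a connected component of a Shimura variety for $\GG$, with reflex field $\ell$.

Let $\wt\GG$ be the group of unitary similitudes, so that $\wt\GG(\BQ)=\{x\in\CD:xx^*\in\BQ^\times\}$. By Hilbert's Theorem 90, $\GG(\BQ)=\wt\GG(\BQ)/\ell^\times$. The Shimura varieties for $\wt\GG$ are of PEL type \cite{Kt}. A point $z\in\BB$ gives an element $J_z\in\CD\otimes\BR$, and left multiplication by $J_z$ is a complex structure on $\CD\otimes\BR$. This defines, up to isogeny, an abelian variety $A_z$ of dimension $9$ with $H_1(A_z,\BQ)=\CD$ and with $\CD$ acting on the right.

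A connected component $Y'$ of a Shimura variety for $\wt\GG$ of small enough level maps onto $Y$. By the theory of canonical models \cite{D}, the varieties $Y'$ and $Y$ and this map are defined over $\ell^{\mathrm{ab}}$. For $x\in\wt\GG(\BQ)$, left multiplication by $x$ is a $\CD$-linear quasi-isogeny $A_z\to A_{xz}$. Hence every $y\in Y(\BC)$ determines a $\CD$-linear isogeny class $A_y$. The moduli interpretation of $Y'$ gives
\begin{equation}\label{ECONJ}
A_{\gamma y}=\gamma A_y\quad\text{for }\gamma\in\CG .
\end{equation}

Let $y$ be a point of type $A_2$ and let $z\in\BB$ lie over it. The stabilizer of $z$ in $\Gamma$ has order $3$. Lift a generator to $x\in\wt\GG(\BQ)$. Then $x\notin\ell$, $x^3\in\ell$, and $x$ commutes with $J_z$. The algebra of $\CD$-linear endomorphisms of $A_y$ is the centralizer of $J_z$ in $\CD$. It contains the cubic field $L=\ell(x)$, and it is not all of $\CD$ because $J_z$ is not central. Since $\CD$ is a division algebra of degree $3$, it equals $L$. Moreover $L/\ell$ is not Galois, because $\ell$, and therefore $L$, contains no primitive cube root of unity.

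The Lie algebra of $A_y$ is a module over $\CD\otimes_\BQ\BC=M_3(\BC)\times M_3(\BC)$. As the signature is $(2,1)$, its isotypic components have dimensions $6$ and $3$. The smaller one is simple, so $L$ acts on it through an embedding $L\to\BC$. The image $L_y\subset\BC$ depends only on $y$, and $L_{\gamma y}=\gamma(L_y)$ by \eqref{ECONJ}.

The extension $L_y/\ell$ is cubic and not Galois. So it has three distinct conjugates in $\BC$ and is linearly disjoint from $\ell^{\mathrm{ab}}$. Hence $\CG$ permutes these conjugates transitively, and the orbit of $y$ has at least three points. They are all of type $A_2$.
\end{proof}

\subsection{Proof of Theorem \ref{THMSING}}

By Theorem \ref{THMFPP}(3), $\Gamma$ is the fundamental group of the smooth locus of $Y$. Let $W\to Y$ be the cover $S_3\to Y$ if $a=15$ and the cover $P_7\to Y$ if $a=7$. We claim that $W$ is the only cover of $Y$ with its Galois group that is \'etale over the smooth locus.
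\begin{itemize}
\item If $a=15$, then $\pi_1(S_3)=[\Pi,\Pi]$ is normal of index $9$ in $\Gamma$. A group of order $9$ is abelian, so $\pi_1(S_3)=[\Gamma,\Gamma]$.
\item If $a=7$, then $\Pi$ has no nontrivial solvable quotient of odd order, since $H_1(P_7,\BZ)$ is a $2$-group. So $\Pi$ is the only normal subgroup of index $21$ in $\Gamma$.
\end{itemize}
It follows that the action of each $\gamma\in\CG$ on $Y$ lifts to a $\gamma$-semilinear automorphism of $W$. These lifts form a group $\wt\CG$, which contains the Galois group of $W/Y$ as a normal subgroup. By Lemma \ref{LEMGALOIS}, $\wt\CG$ is transitive on the points of $W$ lying over points of type $A_2$.

\smallskip
\noindent\underline{$n=3$}: The curves $D_{\pm\tau}$ are numerically three times the ample generator of $\Pic(P_{15})$ modulo torsion. If one of them were reducible or nonreduced, it would contain a curve of self-intersection $1$. So they are integral by Theorem \ref{THMFPP}(5). They are distinct, and therefore $s_1$ and $s_2$ have finitely many common zeros.

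Let $\Sigma\subset S_3$ be the set of points where all canonical curves are singular. Each of them contributes at least $4$ to $K_{S_3}^2=27$, so $|\Sigma|\le6$. The set $\Sigma$ is invariant under $\wt\CG$. But the nine points over the singularities of $Y$ form one orbit of $\wt\CG$, and the Galois group of $S_3/Y$, of order $9$, acts freely elsewhere. Thus every orbit has at least nine points and $\Sigma=\emptyset$.

\smallskip
\noindent\underline{$n=4$}: Put $D_i=D_{\tau_i}$. These curves are ample, and $D_1\cap D_2\cap D_3=\emptyset$ by Theorem \ref{THMRITO}. So $D_i\cap D_j$ is finite. Let $\Sigma\subset P_7$ be the set of common singular points of $D_i$ and $D_j$. Since $D_iD_j=9$, we have $|\Sigma|\le2$. As $\sigma$ preserves $\Sigma$, it follows that $\Sigma\subset\Fix(\sigma)$.

Each of the three points of $\Fix(\sigma)$ has stabilizer $\langle\sigma\rangle$ in $\Aut(P_7)$. So an element of $\wt\CG$ taking one of them to another normalizes $\langle\sigma\rangle$. Hence the normalizer $N$ of $\langle\sigma\rangle$ in $\wt\CG$ is transitive on $\Fix(\sigma)$.

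The group $N$ permutes $\tau_1,\tau_2,\tau_3$ and fixes the one singled out by Theorem \ref{THMFPP}(4). Therefore a subgroup of index at most $2$ in $N$ preserves each $D_i$, and so preserves $\Sigma$. This subgroup is still transitive on the three points of $\Fix(\sigma)$. Since $|\Sigma|\le2$, we conclude that $\Sigma=\emptyset$. This proves Theorem \ref{THMSING}.

\section{Extremal Examples}\label{SECEX}

\subsection{A Canonical Pencil of Genus 28}

By Theorem \ref{THMSING} and Bertini's theorem, a general member of the pencil $|K_{S_3}|$ is smooth. It is ample, hence connected, and its genus is $K_{S_3}^2+1=28$. Together with \S\ref{SSSURF}, this proves Theorem \ref{THMSURF}.

\subsection{Bundles over a Curve of Genus 2}

Let $n\in\{3,4\}$ and let $G$ be the deck group of $S_n$ over the fake projective plane. Take a connected \'etale $G$-cover $C\to B$ of a curve of genus $2$. Each nontrivial character of $G$ corresponds to a torsion class $\eta\ne0$ on $B$, and $h^0(K_B+\eta)=1$. So for each $i$ there is a form $\alpha_i\in H^0(K_C)$, unique up to scaling, whose character is inverse to that of $s_i$. Put
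\[
X_n=(S_n\times C)/G .
\]
The diagonal action is free, so $X_n$ is smooth with ample canonical class. Since $\deg K_C=2n$, the K\"unneth formula and \eqref{ESN} give
\begin{equation}\label{EXN}
\begin{gathered}
K_{X_n}^3=54n,\qquad\chi(\omega_{X_n})=n,\qquad h^2(\CO_{X_n})=0,\\
H^0(K_{X_n})=\langle s_1\alpha_1,\dots,s_{n-1}\alpha_{n-1}\rangle .
\end{gathered}
\end{equation}
We choose $C\to B$ so that
\begin{equation}\label{EZEROS}
\text{the divisors of the $\alpha_i$ are reduced and pairwise disjoint.}
\end{equation}
This can be done as follows.
\begin{itemize}
\item For $n=4$, let $B$ be arbitrary, with Weierstrass points $w_1,\dots,w_6$. The classes $\eta_i=w_{2i-1}-w_{2i}$ have order $2$ and sum zero, and $K_B+\eta_i\sim w_{2i-1}+w_{2i}$.
\item For $n=3$, let $B$ be the curve $y^2=c(x)^2-x^3(x-1)^3$, where $c$ is a general cubic polynomial. Put $p_0=(0,c(0))$ and $p_1=(1,c(1))$. The function $y-c(x)$ shows that $\eta=p_0+p_1-K_B$ has order $3$. The members of $|K_B+\eta|$ and $|K_B-\eta|$ are $p_0+p_1$ and its image under the hyperelliptic involution.
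\end{itemize}
The local computations below are made on the \'etale cover $S_n\times C$.

\subsection{Curves of Genus 325}

Let $(x,y)$ be a base point of $|K_{X_4}|$. At most one $\alpha_i$ vanishes at $y$ by \eqref{EZEROS}, and at most two of the $s_i$ vanish at $x$ by Theorem \ref{THMRITO}. So, after renumbering,
\[
s_1(x)=s_2(x)=0,\quad\alpha_3(y)=0,\quad s_3(x)\ne0,\quad\alpha_1(y)\ne0,\quad\alpha_2(y)\ne0 .
\]
In particular the base locus is finite. Since $K_{X_4}$ is ample, the canonical map $X_4\dashrightarrow\PP^2$ is dominant. The differentials of the three sections at $(x,y)$ are
\[
\alpha_1(y)\,ds_1,\qquad\alpha_2(y)\,ds_2,\qquad s_3(x)\,d\alpha_3 .
\]
By Theorem \ref{THMSING} and \eqref{EZEROS}, they span a space of dimension at least $2$.

Hence two general canonical divisors meet transversally at every base point. By Bertini's theorem they do so everywhere. Their intersection is a smooth curve, and it is connected because $K_{X_4}$ is ample. This curve is the canonical fiber $F$. By adjunction,
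\[
2g(F)-2=3K_{X_4}^3=648,
\]
so $g(F)=325$.

\subsection{Surfaces of Geometric Genus 88}

Let $D\subset X_3$ be the divisor of $s_1\alpha_1+\lambda s_2\alpha_2$, where $\lambda\in\BC$ is general. We claim that $D$ has only rational double points.

By Bertini's theorem we need only consider a base point $(x,y)$. By \eqref{EZEROS} and symmetry we may assume that $\alpha_1(y)\ne0$. Then $s_1(x)=0$, and $D$ has local equation
\[
s_1+ts_2=0,\qquad t=\lambda\alpha_2/\alpha_1 .
\]
If $s_2(x)\ne0$, then $t$ has a simple zero at $y$ and $D$ is smooth at $(x,y)$.

Suppose that $s_2(x)=0$ and that $D$ is singular at $(x,y)$. Then $ds_1+t_0\,ds_2=0$ at $x$, where $t_0=t(y)$. By Theorem \ref{THMSING}, $ds_2\ne0$ at $x$, and $t_0$ belongs to a finite set independent of $\lambda$. The function $w=t-t_0$ has a simple zero at $y$. For $t_0=0$ this follows from \eqref{EZEROS}. For $t_0\ne0$ it holds because $t_0/\lambda$ is not a critical value of $\alpha_2/\alpha_1$.

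Take local coordinates $u=s_2$ and $v$ at $x$, and write $s_1+t_0s_2=u\phi(u,v)+\psi(v)$. We have $\psi\not\equiv0$, since $s_1$ and $s_2$ have no common component. The equation of $D$ becomes
\[
u\big(w+\phi(u,v)\big)+\psi(v)=0 ,
\]
which is a singularity of type $A_m$ for some $m$. This proves the claim.

The divisor $D$ is normal and ample, hence irreducible. So the canonical fiber $F$ is birational to $D$, and $p_g(F)=h^0(\omega_D)$. By \eqref{EXN}, $h^1(K_{X_3})=h^2(\CO_{X_3})=0$. The adjunction sequence and \eqref{ERR} now give
\[
p_g(F)=h^0(2K_{X_3})-h^0(K_{X_3})=81+9-2=88 .
\]
This completes the proof of Theorem \ref{THMMAIN}.

\begin{rem}
We do not determine the best constants under the extra hypothesis $p_g\gg0$. For curve fibers, however, that constant is at least $37$. Let $\iota$ be the deck transformation of $S_4$ which fixes $s_3$ and changes the signs of $s_1$ and $s_2$. Let it act on a hyperelliptic curve $C$ of genus $m\ge2$ as the hyperelliptic involution. Then $X=(S_4\times C)/\langle\iota\rangle$ is smooth with ample canonical class, and $H^0(K_X)=\langle s_1,s_2\rangle\otimes H^0(K_C)$ has dimension $2m$. Its canonical fiber is a general member of the pencil $\langle s_1,s_2\rangle$ on $S_4$, which is smooth of genus $37$ by Theorem \ref{THMSING}.
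\end{rem}

\end{document}
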